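\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\begin{document}

\title{Trees in graphs of large linear rank-width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kant\'{e} and Kwon [\emph{European J. Combin.} \textbf{74} (2018), 110-139]
conjectured that for every tree $T$, every graph of sufficiently large linear
rank-width has a vertex-minor isomorphic to $T$. We prove this conjecture.
Consequently, a class of graphs closed under vertex-minors has bounded linear
rank-width if and only if it omits some tree.

The grid theorem for vertex-minors reduces the problem to graphs of bounded
rank-width, and for these we obtain a polynomial bound. A graph of rank-width
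at most $k$ that does not have the complete $m$-ary tree of height $h$ as a
vertex-minor has linear rank-width $O(hk^{2}(k+\log m)\log2k)$. For each fixed
$k$ this is best possible up to a constant factor. One step of the proof resembles the
observation of Brijder, Hoogeboom and Traldi that contraction in the adjacency
matroid of a graph is carried out by local complementation.

\bigskip

Mathematics Subject Classification. 05C50, 05C75, 05C83
\end{abstract}

\section{Introduction}

One of the basic questions about a width parameter is what a graph must
contain when the parameter is large. For path-width the answer was given by
Robertson and Seymour \cite{RS}: graphs of large path-width contain every
fixed tree as a minor. In this paper we answer the corresponding question for
linear rank-width, where minors are replaced by the following notion. Graphs
are finite, and they are simple unless loops are mentioned.

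\begin{definition}
If $v$ is a vertex of $G$, the \emph{local complement} $G^{v}$ is obtained by
reversing the adjacency of every two distinct neighbors of $v$. Graphs related
by a sequence of local complementations are \emph{locally equivalent}. A
\emph{vertex-minor} of $G$ is a graph obtained from $G$ by local
complementations and vertex deletions.
\end{definition}

Let $\mathcal{A}(G)$ be the adjacency matrix of $G$ over $GF(2)$, and let
$V=V(G)$. The \emph{cut-rank} $\rho(X)=\rho_{G}(X)$ of a set $X\subseteq V$ is
the rank of the submatrix of $\mathcal{A}(G)$ with rows $X$ and columns
$V\backslash X$.

\begin{definition}
\label{widths}The \emph{linear rank-width} $\lambda(G)$ is the least $k$ for
which $V$ has an ordering whose initial segments all have cut-rank at most
$k$. The \emph{rank-width} of $G$ is the least $k$ for which there is a rooted
binary tree with leaf-set $V$, such that the set of leaves below each node has
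cut-rank at most $k$.
\end{definition}

Rank-width was introduced by Oum and Seymour \cite{OS}. Its unavoidable
vertex-minors were determined by Geelen, Kwon, McCarty and Wollan.

\begin{theorem}
\label{grid} \cite{GKMW} For every circle graph $H$ there is an integer $k$
such that every graph of rank-width greater than $k$ has a vertex-minor
isomorphic to $H$.
\end{theorem}

Kant\'{e} and Kwon \cite{KK} conjectured that trees play the same role for
linear rank-width. Our main result confirms their conjecture.

\begin{theorem}
\label{main}For every tree $T$ there is an integer $n$ such that every graph
$G$ with $\lambda(G)\geq n$ has a vertex-minor isomorphic to $T$.
\end{theorem}

\begin{corollary}
\label{classes}1. A class of graphs closed under vertex-minors and isomorphism
has bounded linear rank-width if and only if it omits some tree.

2. The graphs with no vertex-minor isomorphic to $H$ have bounded linear
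rank-width if and only if $H$ has rank-width at most 1.
\end{corollary}

The closest earlier results known to us are these.

1. Kant\'{e} and Kwon \cite{KK} proved the conjecture for distance-hereditary
graphs, and more generally for every class whose prime full subgraphs have
bounded linear rank-width.

2. The theorem of Kwon, McCarty, Oum and Wollan \cite{KMOW} on rank-depth
implies the conjecture when $T$ is a path. This covers caterpillars too, as
they are vertex-minors of paths \cite{KO}. For every tree that is not a
caterpillar, the analogous statement about pivot-minors is false \cite{DDJ}.

3. Boja\'{n}czyk and Ohlmann \cite{BO} proved that all trees can be produced
from any class of unbounded linear clique-width (equivalently, unbounded
linear rank-width) by a transduction in counting monadic second-order logic.
Taking vertex-minors is one particular transduction of this kind \cite{CO}.
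Theorem \ref{main} shows that it always suffices.

Trees are circle graphs, so Theorem \ref{grid} allows us to confine our
attention to graphs of bounded rank-width. For these we prove an explicit
bound, without using Theorem \ref{grid}. Let $T_{h,m}$ be the rooted tree in
which every leaf is at distance $h$ from the root, and every other vertex has
$m$ children. Logarithms are to base 2.

\begin{theorem}
\label{bound}Let $h,k\geq1$ and $m\geq2$. If $G$ has rank-width at most $k$
and
\[
\lambda(G)\geq102\,hk^{2}(k+\log m)\log(4k),
\]
then $G$ has a vertex-minor isomorphic to $T_{h,m}$.
\end{theorem}

For fixed $k$ the bound is $O(h\log m)$, and this order is necessary even when
$k=1$; see Section 7. Theorem \ref{bound} is a vertex-minor counterpart of the
theorem of Groenland, Joret, Nadara and Walczak \cite{GJNW} that a graph of
tree-width $k$ with no subdivision of $T_{h,2}$ has path-width $O(hk)$.

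Brijder, Hoogeboom and Traldi \cite{BHT}
study the \emph{adjacency matroid} of a looped graph, the binary matroid
represented by its adjacency matrix, and show that contracting an element $v$
amounts to deleting $v$ after suitable local complementations. Thus a
prescribed linear dependence can be kept while a vertex is removed, provided
that the manner of removal is chosen to suit the dependence. In Section 3 we
use a similar property of isotropic systems to lower the cut-rank of a set while removing only vertices outside
it. The outcome is Theorem \ref{split} below.

From now on $k$ and $w$ are positive integers, and
\[
d=\lceil\log(2k+1)\rceil,\qquad a=2k^{2}+3k,\qquad g=(a+2k)d+6k.
\]
Note that $d\geq2$, $2^{d}>2k$ and $2^{d}>k+2$.

\begin{theorem}
\label{split}If $G$ has rank-width at most $k$ and $\lambda(G)\geq w+a$, then
$G$ has a vertex-minor with two components, each of linear rank-width at least
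$w$.
\end{theorem}

To build a tree we need to join such pieces in a controlled way. For
$X\subseteq V$ we write $\lambda(X)$ for the linear rank-width of the full
(i.e., induced) subgraph $G[X]$, and we call $X$ \emph{connected} if $G[X]$
is. A \emph{neighbor} of $X$ is a vertex outside $X$ that is adjacent to some
element of $X$.

\begin{definition}
Pairwise disjoint sets $H_{1},...,H_{n}\subseteq V$ are \emph{blades of weight
}$w$ if each is connected, each has $\lambda(H_{i})\geq w$, and no edge joins
two of them. A \emph{tripod} consists of three blades and a connected set,
disjoint from them, that contains exactly one neighbor of each blade. A
\emph{fan of size }$n$ consists of $n$ blades and a common neighbor of all of
them, the \emph{hub}.
\end{definition}

In particular, a fan of size 3 is a tripod. The next two theorems are proven
in Sections 4 and 5. The first is modeled on the familiar description of the
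path-width of a tree through three branches at a vertex \cite{EST}.

\begin{theorem}
\label{tripod}If $G$ has rank-width at most $k$ and $\lambda(G)\geq w+g$, then
some graph locally equivalent to $G$ contains a tripod of weight $w$.
\end{theorem}

\begin{theorem}
\label{fan}Let $t\geq1$. If $G$ has rank-width at most $k$ and
$\lambda(G)\geq w+4gt+1$, then some graph locally equivalent to $G$ contains a
fan of size $2^{t}$ and weight $w$.
\end{theorem}

The tree is then grown inside the blades of a fan, by induction on its height.
The induction requires a statement that also controls the edges leaving the
tree.

\begin{definition}
To \emph{reduce} a set $X\subseteq V(G)$ is to apply to $G$ a sequence of
local complementations at vertices of $X$ and deletions of vertices of $X$.
\end{definition}

\begin{theorem}
\label{rooted}Let $h\geq0$ and $m\geq2$, and put $t=k+2+\lceil\log m\rceil$
and $c=2kd+4gt+1$. Suppose $G$ has rank-width at most $k$, $X$ is a connected
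set with $\rho(X)\leq k+2$ and $\lambda(X)\geq1+hc$, and $z$ is a neighbor of
$X$. Then $X$ can be reduced so that its remaining vertices induce a copy of
$T_{h,m}$, the root of this tree is adjacent to $z$, and no other vertex of
the tree has a neighbor outside the tree.
\end{theorem}

In Section 6 we prove Theorem \ref{rooted}, and deduce Theorems \ref{main} and
\ref{bound} and Corollary \ref{classes}.

\section{Cut-ranks and linear rank-width}

We begin with five standard facts; see \cite{O} for (i) and (iii).

(i) Cut-rank is unchanged by local complementation, and it is submodular:
$\rho(X\cup Y)+\rho(X\cap Y)\leq\rho(X)+\rho(Y)$. Every vertex-minor of $G$ is
a full subgraph of a graph locally equivalent to $G$. Hence neither rank-width
nor linear rank-width increases when we pass to a vertex-minor. The linear
rank-width of a graph is the largest linear rank-width of a component.

(ii) If $v\in X$ then $G^{v}[X]=G[X]^{v}$, and this graph is connected if
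$G[X]$ is. In particular, any vertex-minor of $G[X]$ can be made a full
subgraph by local complementations of $G$ at vertices of $X$. If $x\notin X$
is not a neighbor of $X$, then reducing $X$ neither creates nor destroys an
edge incident on $x$.

(iii) If $u$ and $v$ are adjacent, the \emph{pivot} $((G^{u})^{v})^{u}$ is
obtained as follows. Among the vertices other than $u$ and $v$, form three
classes: those adjacent to $u$ only, to $v$ only, and to both. Reverse the
adjacency of every two vertices in different classes, and then interchange the
names of $u$ and $v$.

(iv) If $p$ is an interior vertex of an induced path, then the other vertices
of the path form an induced path in $G^{p}-p$, with the same ends. We call
this \emph{smoothing} $p$.

(v) If $G$ is connected and has more than one vertex, then for each $v$ at
least one of $G-v$, $G^{v}-v$ is connected. Indeed, suppose $G-v$ is
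disconnected. Neighbors of $v$ in different components of $G-v$ are adjacent
in $G^{v}$, so the neighbors of $v$ form a connected set in $G^{v}-v$. Every
component of $G^{v}-v$ meets this set.

\begin{lemma}
\label{concat}Suppose $V$ is the disjoint union of $V_{1},...,V_{n}$, and
$\rho(V_{1}\cup...\cup V_{i})\leq r$ for every $i$. Then
$\lambda(G)\leq2r+\max_{i}\lambda(V_{i})$. If $n=2$ then $2r$ may be replaced
by $r$.
\end{lemma}

\begin{proof}
List $V_{1},...,V_{n}$ in turn, each in an optimal order. An initial segment
has the form $P\cup Q$, where $P=V_{1}\cup...\cup V_{i-1}$ and $Q$ is an
initial segment of $V_{i}$. Let $R=V_{i+1}\cup...\cup V_{n}$. In the matrix
that defines $\rho(P\cup Q)$, the rows from $P$ have rank at most $r$, and so
do the columns from $R$. What remains has rank at most $\lambda(V_{i})$. If
$n=2$ then $P$ or $R$ is empty.
\end{proof}

In particular, deleting one vertex lowers $\lambda$ by at most 1.

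The number $\lambda(X)$ may change under local complementation at a vertex
outside $X$, so an invariant substitute is useful. Let $\omega(X)$ be the
least $r$ for which $X$ has an ordering whose initial segments all have
cut-rank at most $r$ \emph{in }$G$.

\begin{lemma}
\label{robust}The number $\omega(X)$ is unchanged by local complementation,
and
\[
\lambda(X)\leq\omega(X)\leq\lambda(X)+\rho(X).
\]
Consequently, if $H$ is a vertex-minor of $G$ with $X\subseteq V(H)$ then
$\lambda(H[X])\geq\lambda(G[X])-\rho_{G}(X)$.
\end{lemma}

\begin{proof}
Invariance follows from (i). The displayed inequalities hold because
$\rho_{G[X]}(Q)\leq\rho_{G}(Q)\leq\rho_{G[X]}(Q)+\rho_{G}(X)$ for every
$Q\subseteq X$. For the last assertion, apply the first inequality in $G$, and
the second in a locally equivalent graph that has $H$ as a full subgraph.
\end{proof}

For the rest of this section suppose $G$ has rank-width at most $k$, and fix a
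binary tree as in Definition \ref{widths}. We call the set of leaves below a
node a \emph{cluster}. Every cluster has cut-rank at most $k$, and any two
clusters are nested or disjoint. A cluster with more than one element is the
disjoint union of its two children.

\begin{lemma}
\label{clusters}Suppose $D\subseteq V$, $t\geq0$ and $\lambda(D)\geq w+2kt$.
Then there are $2^{t}$ pairwise disjoint clusters $X$ with
$w\leq\lambda(X\cap D)<w+k$.
\end{lemma}

\begin{proof}
Call a cluster $X$ \emph{heavy} if $\lambda(X\cap D)\geq w$. A cluster that
contains a heavy cluster is heavy, and no singleton is heavy. We claim that a
cluster $Z$ with $\lambda(Z\cap D)\geq w+2k$ contains two disjoint heavy clusters.

If not, the heavy clusters in $Z$ form a chain
$Z_{1}\subset...\subset Z_{s}=Z$, each a child of the next. List the two
children of $Z_{1}$, followed by
$Z_{2}\backslash Z_{1},...,Z_{s}\backslash Z_{s-1}$. These clusters partition
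$Z$, none of them is heavy, and the union of every nonempty initial part of
the list is a cluster. Lemma \ref{concat}, applied to $G[Z\cap D]$, gives
$\lambda(Z\cap D)<w+2k$. This proves the claim.

The claim holds for every $w$, so applying it in $t$ rounds yields $2^{t}$
disjoint heavy clusters. Replace each by a minimal heavy cluster $X$ inside
it. Neither child of $X$ is heavy, so $\lambda(X\cap D)<w+k$ by the case $n=2$
of Lemma \ref{concat}.
\end{proof}

The sets $X\cap D$ need not have cut-rank at most $k$ in $G$, but one of them
does if there are enough of them. This keeps the cut-ranks from growing in the
arguments of Sections 4 and 6.

\begin{lemma}
\label{small}Suppose $\rho(D)<2^{d}$ and $\lambda(D)\geq w+2kd$. Then there is
a set $Y\subseteq D$ with $\rho(Y)\leq k$ and $w\leq\lambda(Y)<w+k$.
\end{lemma}

\begin{proof}
Let $X_{1},...,X_{2^{d}}$ be clusters given by Lemma \ref{clusters}, and let
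$D_{i}=D\cup X_{1}\cup...\cup X_{i}$. As $X_{i}\cap D_{i-1}=X_{i}\cap D$,
submodularity gives
\[
\rho(D_{i})+\rho(X_{i}\cap D)\leq\rho(D_{i-1})+k.
\]
If $\rho(X_{i}\cap D)>k$ for every $i$, then
$\rho(D_{2^{d}})\leq\rho(D)-2^{d}<0$, which is impossible. Hence some
$X_{i}\cap D$ may serve as $Y$.
\end{proof}

\section{Adjacency matroids and Theorem \ref{split}}

\subsection{Carrying cycles to a vertex-minor}

Suppose $S\subseteq V$ has characteristic vector $\xi$, and let
$\eta=\mathcal{A}(G)\xi$. If we attach a loop to each $v\in S$ with
$\eta_{v}=1$, then $S$ lies in the cycle space of the adjacency matroid of the
resulting looped version of $G[S]$. We record this information in the function
\[
x_{S}:V\rightarrow GF(2)^{2},\qquad x_{S}(v)=(\xi_{v},\eta_{v}).
\]
The value $(1,1)$ marks a looped element of the cycle, and $(1,0)$ marks an
unlooped element. The functions $x_{S}$ form a vector space $L(G)$; it is
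Bouchet's isotropic system of $G$ \cite{Bo}. Let $L_{G}(X)$ be the subspace of
functions that vanish outside $X$. Then $x_{S}\in L_{G}(X)$ if and only if
$S\subseteq X$ and the columns from $S$ sum to zero in the rows from
$V\backslash X$. Hence
\begin{equation}
\dim L_{G}(X)=\left\vert X\right\vert -\rho_{G}(X). \label{dim}
\end{equation}

According to \cite{BHT}, where local complementation also toggles the loops at
neighbors, a looped element $v$ of an adjacency matroid is contracted by
passing to $G^{v}-v$. An unlooped element is contracted by passing to $G-v$ if
it is isolated, and to $(G^{u})^{v}-v$ if it has an unlooped neighbor $u$. We
need to know that the same recipes carry a whole subspace of $L(G)$, so long
as its members agree about the status of $v$. In Bouchet's terminology this
describes an elementary minor; we include the short verification. For a
subspace $W\subseteq L(G)$, let $W(v)=\{x(v)\mid x\in W\}$.

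\begin{lemma}
\label{carry}Suppose $W$ is a subspace of $L(G)$ and $\dim W(v)\leq1$. Then
there are a vertex-minor $H$ of $G$ with $V(H)=V\backslash\{v\}$ and linear
automorphisms $\theta_{y}$ of $GF(2)^{2}$, one for each $y\neq v$, such that
for every $x\in W$ the function $y\mapsto\theta_{y}(x(y))$ lies in $L(H)$.
\end{lemma}

\begin{proof}
Let $u$ be any vertex, let $e_{u}$ be its unit vector, and let
$n=\mathcal{A}(G)e_{u}$. Then
$\mathcal{A}(G^{u})=\mathcal{A}(G)+nn^{tr}+\operatorname{diag}(n)$. If
$\eta=\mathcal{A}(G)\xi$ then $n^{tr}\xi=\eta_{u}$, and as $n_{u}=0$ we have
\[
\mathcal{A}(G^{u})(\xi+\eta_{u}e_{u})=\eta+\operatorname{diag}(n)\xi.
\]
Therefore $L(G)$ is mapped into $L(G^{u})$ by applying
$(\alpha,\beta)\mapsto(\alpha+\beta,\beta)$ at $u$, applying
$(\alpha,\beta)\mapsto(\alpha,\alpha+\beta)$ at each neighbor of $u$, and
changing nothing elsewhere.

If $v$ is isolated or $W(v)\subseteq\{(0,0),(0,1)\}$, then every element of
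$W$ restricts to an element of $L(G-v)$, and we take $H=G-v$. If $W(v)$ is
spanned by $(1,1)$, local complementation at $v$ changes this value to
$(0,1)$, and we take $H=G^{v}-v$. If $W(v)$ is spanned by $(1,0)$ and $v$ has
a neighbor $u$, local complementation at $u$ changes this value to $(1,1)$,
and we take $H=(G^{u})^{v}-v$.
\end{proof}

\begin{lemma}
\label{halve}Suppose $V$ is the disjoint union of $X$, $A$ and $B$, with
$\rho(X)>0$ and $\rho(B)\leq\rho(A)$. Then $G$ has a vertex-minor $H$ with
$V(H)=X\cup B$ and $\rho_{H}(X)<\rho_{G}(X)$.
\end{lemma}

\begin{proof}
We have $\rho(X\cup A)=\rho(B)<\rho(X)+\rho(A)$. By (\ref{dim}), there is an
$x\in L_{G}(X\cup A)$ that does not lie in $L_{G}(X)+L_{G}(A)$. Let $W$ be
spanned by $x$ and $L_{G}(X)$, so that $\dim W=\dim L_{G}(X)+1$.

Every element of $W$ vanishes on $B$. An element of $W$ that also vanishes on
$X$ lies in $L_{G}(A)$, and so it is zero by the choice of $x$. That is,
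restriction to $X$ is injective on $W$. Finally, for each $v\in A$ the space
$W(v)$ is spanned by $x(v)$, and has dimension at most 1.

These properties survive when we apply an automorphism at each vertex and
discard a vertex of $A$. We may therefore use Lemma \ref{carry} to remove the
vertices of $A$ one at a time. We obtain a vertex-minor $H$ on $X\cup B$ and
an injective linear map $W\rightarrow L_{H}(X)$. The result follows from
(\ref{dim}).
\end{proof}

\subsection{Theorem \ref{split}}

Suppose $\lambda(G)\geq w+a=(w+k)+2k(k+1)$. Lemma \ref{clusters} provides
$2^{k+1}$ disjoint clusters of linear rank-width at least $w+k$. Choose
$2^{k}+1$ of them, say $X,Y_{1},...,Y_{2^{k}}$, and delete all other vertices.
The cut-rank of $X$ is at most $k$.

Now perform the following step $k$ times. Divide the remaining sets $Y_{i}$
into two equally numerous groups, and name their unions $A$ and $B$ so that
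$\rho(B)\leq\rho(A)$ in the current graph. If $\rho(X)=0$, delete $A$.
Otherwise, remove $A$ using Lemma \ref{halve}.

We arrive at a vertex-minor $H$ whose vertex-set is $X\cup Y_{i}$ for a single
$i$, and in which $\rho_{H}(X)=0$. Thus no edge of $H$ joins $X$ to $Y_{i}$.
Both sets have cut-rank at most $k$ in $G$, so Lemma \ref{robust} shows that
$H[X]$ and $H[Y_{i}]$ have linear rank-width at least $w$. We keep one
component of largest linear rank-width from each. $\blacksquare$

The plan of finding many pieces of small cut-rank in a rank-decomposition, and
then separating some of them at the expense of the others, also appears in the
proof of the Erd\H{o}s-P\'{o}sa property for circle graphs as vertex-minors
\cite{EP}.

\section{Theorem \ref{tripod}}

Suppose $G$ has rank-width at most $k$, and no graph locally equivalent to $G$
contains a tripod of weight $w$. We must show that $\lambda(G)<w+g$, and we
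may assume that $G$ is connected.

A \emph{core} of a set $Y$ is a connected subset $H\subseteq Y$ such that
$\lambda(H)\geq w$ and all neighbors of $H$ lie in $Y$. We call $Y$ a
\emph{terminal} if it has a core, $\rho(Y)\leq k$, and
$\omega(Y)\leq w+ad+2k$. Among all graphs locally equivalent to $G$, choose
one with as many pairwise disjoint terminals as possible. We may assume that
this graph is $G$. Let the terminals be $Y_{1},...,Y_{N}$, with cores
$H_{1},...,H_{N}$; for the moment $N$ may be 0.

We may also assume that every $Y_{i}$ is connected. For let $Y_{i}^{\prime}$
be the vertex-set of the component of $G[Y_{i}]$ that contains $H_{i}$. If
$Q\subseteq Y_{i}$ then no edge joins $Q\cap Y_{i}^{\prime}$ to
$Q\backslash Y_{i}^{\prime}$, so $\rho(Q\cap Y_{i}^{\prime})\leq\rho(Q)$.
Hence $\rho(Y_{i}^{\prime})\leq\rho(Y_{i})$ and
$\omega(Y_{i}^{\prime})\leq\omega(Y_{i})$, and $Y_{i}^{\prime}$ is a terminal
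with the same core.

\begin{lemma}
\label{light}If $D$ is disjoint from $Y_{1},...,Y_{N}$ and $\rho(D)\leq2k$,
then $\lambda(D)<w+ad+2kd$.
\end{lemma}

\begin{proof}
Suppose not. Lemma \ref{small} gives a set $Y\subseteq D$ with $\rho(Y)\leq k$
and $w+ad\leq\lambda(Y)<w+ad+k$. By Lemma \ref{robust},
$\omega(Y)\leq w+ad+2k$.

Apply Theorem \ref{split} to $G[Y]$, then to each of the two resulting
components, and so on for $d$ rounds. We find that $G[Y]$ has a vertex-minor
with $2^{d}\geq2k+1$ components of linear rank-width at least $w$. By (ii),
local complementations at vertices of $Y$ transform $G$ into a graph
$G^{\prime}$ in which $Y$ contains $2k+1$ blades of weight $w$. No vertex of a
core $H_{i}$ is a neighbor of $Y$, so the edges incident on the cores do not
change. As $\rho$ and $\omega$ are invariant, $Y_{1},...,Y_{N}$ are terminals
of $G^{\prime}$.

Consider the submatrix of $\mathcal{A}(G^{\prime})$ with rows $Y$ and columns
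$V\backslash Y$, and choose at most $k$ vertices whose columns span its column
space. A blade with a neighbor outside $Y$ must have one of the chosen
vertices as a neighbor. Each chosen vertex is a neighbor of at most two
blades, because $G^{\prime}$ has no tripod. So some blade has no neighbor
outside $Y$, and it is a core of $Y$. Then $G^{\prime}$ has $N+1$ disjoint
terminals, a contradiction.
\end{proof}

If $N=0$, we are done by Lemma \ref{light} with $D=V$. Suppose $N\geq1$.

\begin{lemma}
\label{nothree}No connected set $C$ is disjoint from three of the terminals
$Y_{i}$ and has a neighbor in each of the three.
\end{lemma}

\begin{proof}
Suppose $C$ has this property for $Y_{1},Y_{2},Y_{3}$. For $1\leq i\leq3$ take
a shortest path in $G[Y_{i}]$ from the set of neighbors of $C$ to $H_{i}$. Its
first vertex is not in $H_{i}$, because $H_{i}$ has no neighbor outside
$Y_{i}$. Let $P_{i}$ consist of all vertices of this path except the last.
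Then $P_{i}$ is disjoint from $H_{i}$ and contains exactly one neighbor of
$H_{i}$. The cores $H_{1},H_{2},H_{3}$ and the connected set
$C\cup P_{1}\cup P_{2}\cup P_{3}$ form a tripod of weight $w$, a contradiction.
\end{proof}

We refer to the vertex-sets of the components of $G-(Y_{1}\cup...\cup Y_{N})$
as \emph{gaps}. As $G$ is connected, Lemma \ref{nothree} shows that each gap
has neighbors in either one or two of the terminals. Its cut-rank is then at
most $2k$, so Lemma \ref{light} applies to it. Recalling that $d\geq2$, we see
that every gap and every terminal has linear rank-width less than $w+ad+2kd$.

Define a graph $\Gamma$ on $\{1,...,N\}$ by making distinct $i$ and $j$
adjacent if an edge joins $Y_{i}$ to $Y_{j}$, or some gap has neighbors in
both. Then $\Gamma$ is connected. It has no vertex $i$ of degree greater than
2, for otherwise the union of $Y_{i}$ with all the gaps adjacent to it would
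contradict Lemma \ref{nothree}. Hence $\Gamma$ is a path or a cycle, and we
may number the terminals so that every edge of $\Gamma$ is $\{1,N\}$ or has
the form $\{i,i+1\}$.

List $Y_{1},...,Y_{N}$ in order, and insert the gaps as follows. A gap
adjacent only to $Y_{i}$, or to both $Y_{i}$ and $Y_{i+1}$, is placed after
$Y_{i}$ and before any later terminal. Each remaining gap is adjacent to
$Y_{1}$ and $Y_{N}$, and is placed after $Y_{N}$. Let $P$ be the union of an
initial part of this list, and let $Y_{i}$ be the last terminal in $P$. Every
edge between $P$ and $V\backslash P$ has an end in $Y_{1}$, in $Y_{i}$, or (if
$i<N$) in $Y_{i+1}$. Each of these terminals lies on one side of the cut and
has cut-rank at most $k$, so $\rho(P)\leq3k$. Lemma \ref{concat} now gives
\[
\lambda(G)<w+ad+2kd+6k=w+g,
\]
as required. $\blacksquare$

\section{Theorem \ref{fan}}

In the two lemmas of this section, $G$ is a graph of rank-width at most $k$
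with $V(G)=X\cup\{u\}$, where $X$ is connected and $u$ is a neighbor of $X$.

\begin{definition}
A \emph{broom} at $u$, of \emph{length} $\ell\geq0$, \emph{size} $n$ and
\emph{weight} $w$, is a graph whose vertex-set is the disjoint union of an
induced path $u=p_{0},...,p_{\ell}$ and $n$ blades of weight $w$, such that
$p_{\ell}$ is the unique neighbor of each blade.
\end{definition}

We say $X$ \emph{yields} a broom if reducing $X$ can turn $G$ into that broom.
If $\ell\geq2$, smoothing $p_{1}$ lowers the length by 1. If $\ell=2$,
pivoting on $p_{1}p_{2}$ and then deleting $p_{1}$ and $p_{2}$ lowers the
length to 0, by (iii). Neither operation changes the subgraphs induced by the
blades. So a broom of length at least 2 can be reduced to a broom of length 0,
and also to a broom of length 1, with the same size and weight.

\begin{lemma}
\label{two}If $\lambda(X)\geq w+2g$ then $X$ yields a broom at $u$ of size 2
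and weight $w$.
\end{lemma}

\begin{proof}
By Theorem \ref{tripod} and (ii), we may assume that $X$ contains a tripod of
weight $w+g$. Let its blades be $H_{1},H_{2},H_{3}$, let $C$ be its connected
set, and let $z_{i}$ be the neighbor of $H_{i}$ in $C$. Take a shortest path
from $u$ to the tripod and remove its last vertex. This leaves an induced path
$P$ from $u$ to a vertex $y$, possibly $y=u$, such that $y$ is the only
neighbor of the tripod on $P$. Delete all vertices outside $P$ and the tripod.

If $y$ is a neighbor of two blades, then these blades and $P$ form a broom.
Otherwise we may assume that $y$ is not a neighbor of $H_{1}$ or $H_{2}$. The
set $C^{\prime}=C\cup H_{3}\cup\{y\}$ is connected, and among its vertices
only $y$, $z_{1}$ and $z_{2}$ can have neighbors outside $C^{\prime}$. Using
(v), remove the other vertices of $C^{\prime}$ one at a time while keeping
$C^{\prime}$ connected. This changes only edges within $C^{\prime}$, and
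leaves one of four cases.

\textbf{Case 1}. If $z_{1}=z_{2}$, extend $P$ to $z_{1}$ and use the blades
$H_{1}$ and $H_{2}$.

\textbf{Case 2}. If $z_{1},y,z_{2}$ is an induced path, use $P$ and the blades
$H_{1}\cup\{z_{1}\}$ and $H_{2}\cup\{z_{2}\}$.

\textbf{Case 3}. If $y,z_{1},z_{2}$ is an induced path, extend $P$ to $z_{1}$
and use the blades $H_{1}$ and $H_{2}\cup\{z_{2}\}$. The path $y,z_{2},z_{1}$
is symmetric.

\textbf{Case 4}. Suppose $y,z_{1},z_{2}$ form a triangle. If $y\neq u$,
complement locally at $y$ and delete $y$. This removes the edge $z_{1}z_{2}$
and joins the predecessor of $y$ on $P$ to both $z_{1}$ and $z_{2}$, so we
finish as in Case 2.

If $y=u$ in Case 4, delete every vertex outside $\{u,z_{1}\}\cup H_{1}$. As
$\lambda(H_{1})\geq w+g$, local complementations at vertices of $H_{1}$
produce a tripod of weight $w$ inside $H_{1}$. Repeat the argument with this
tripod. The only neighbor of $u$ is $z_{1}$, which is not in the new tripod,
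so this time $y\neq u$.
\end{proof}

We cannot choose whether Lemma \ref{two} produces length 0 or length 1. The
next lemma keeps track of both possibilities.

\begin{lemma}
\label{product}Suppose $s\geq0$ and $\lambda(X)\geq w+2gs$. Then there are
positive integers $n_{0}$ and $n_{1}$ with $n_{0}n_{1}\geq2^{s}$, such that
the following hold.

1. $X$ yields a broom at $u$ of length 0, size $n_{0}$ and weight $w$.

2. If $n_{1}>1$, then $X$ also yields a broom at $u$ of length 1, size $n_{1}$
and weight $w$.
\end{lemma}

\begin{proof}
The graph $G$ is itself a broom of length 0 and size 1, which settles the case
$s=0$. Suppose $s>0$. By Lemma \ref{two} and the remarks preceding it, $X$
yields a broom of length $\ell\in\{0,1\}$ with two blades $H$ and $H^{\prime}$
of weight $w+2g(s-1)$. Let $y=p_{\ell}$. Apply the inductive hypothesis to
$H$ and to $H^{\prime}$, with $y$ in place of $u$, and call the resulting
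pairs $(b_{0},b_{1})$ and $(b_{0}^{\prime},b_{1}^{\prime})$. We may assume
$b_{1}\geq b_{1}^{\prime}$, so that
\[
(b_{0}+b_{0}^{\prime})b_{1}\geq b_{0}b_{1}+b_{0}^{\prime}b_{1}^{\prime}
\geq2^{s}.
\]

As $y$ is the only neighbor of either blade, the two blades can be reduced
independently. Reducing both gives a broom at $y$ of length 0 and size
$b_{0}+b_{0}^{\prime}$. If $b_{1}>1$, reducing $H$ and deleting $H^{\prime}$
gives a broom at $y$ of length 1 and size $b_{1}$.

If $\ell=0$, we take $(n_{0},n_{1})=(b_{0}+b_{0}^{\prime},b_{1})$. If
$\ell=1$, these brooms at $y$ become brooms at $u$ of lengths 1 and 2
respectively, and the second can be reduced to length 0. We then take
$(n_{0},n_{1})=(b_{1},b_{0}+b_{0}^{\prime})$; when $b_{1}=1$, assertion 1 is
satisfied by $G$ itself.
\end{proof}

To prove Theorem \ref{fan}, we may assume that $G$ is connected. Choose a
vertex $u$ that is not a cut vertex, and let $X=V\backslash\{u\}$. Then
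$\lambda(X)\geq w+4gt$, so Lemma \ref{product} applies with $s=2t$. One of
$n_{0},n_{1}$ is at least $2^{t}$, and the corresponding broom contains the
required fan, with hub $p_{\ell}$. By (i), this broom is a full subgraph of a
graph locally equivalent to $G$. $\blacksquare$

\section{Trees as vertex-minors}

\subsection{Theorem \ref{rooted}}

We use induction on $h$. If $h=0$, keep one neighbor of $z$ in $X$ and delete
the rest of $X$. Suppose $h>0$, and let $w=1+(h-1)c$ and $M=2^{t}$. Every
operation below takes place at a vertex of $X$.

Step 1. \emph{Finding a fan of small cut-rank.} We have
$\rho(X)\leq k+2<2^{d}$ and $\lambda(X)\geq(w+4gt+1)+2kd$. Lemma \ref{small}
gives a set $Y\subseteq X$ with $\rho(Y)\leq k$ and $\lambda(Y)\geq w+4gt+1$.
By Theorem \ref{fan} and (ii), after local complementations at vertices of $Y$
we may assume that $Y$ contains a fan of weight $w$, with hub $y$ and blades
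$H_{1},...,H_{M}$. The set $X\cup\{z\}$ is still connected.

Take a shortest path in $G[X\cup\{z\}]$ from $z$ to the fan, and remove its
last vertex. This leaves a path $P$ from $z$ to a vertex $p$, possibly $p=z$,
such that $p$ is the only neighbor of the fan on $P$. If $p$ is a neighbor of
some blade, number the blades so that it is a neighbor of $H_{M}$. Otherwise
$p$ is adjacent to $y$. Delete the vertices of $X$ that belong neither to $P$
nor to the fan.

Let $U=H_{1}\cup...\cup H_{M}$. Every neighbor of $U$ is $y$, is $p$, or lies
outside $Y$. Hence $\rho(U)\leq k+2$. As no edge joins two blades,
$\rho(H_{i})\leq k+2$ for each $i$ as well.

Step 2. \emph{Growing trees in the blades.} By (ii), reducing one blade does
not affect the edges incident on another. So we may apply the inductive
hypothesis to $H_{1},...,H_{M-1}$ in turn, with $y$ in place of $z$. Each of
these blades becomes a copy of $T_{h-1,m}$ whose root is adjacent to $y$, and
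in which only the root has neighbors outside the tree. These outside neighbors
are not in $U$.

The remaining vertices of $X\cup\{z\}$ still form a connected set. Indeed,
each edge of $P$ has an end that is not a neighbor of $U$, so it has not been
disturbed. The edges incident on $H_{M}$ have not been disturbed either. If
$p$ is a neighbor of $H_{M}$, it is joined to $y$ through $H_{M}$. If not,
then $p$ is not a neighbor of $U$, and the edge $py$ is still present.

Step 3. \emph{Joining the trees.} What is left of $U$ has cut-rank at most
$k+2$. In the matrix defining this cut-rank, the rows of the $M-1$ roots are
nonzero, so they take at most $2^{k+2}-1$ different values. Since
\[
M-1\geq m2^{k+2}-1>m(2^{k+2}-1),
\]
there are $m+1$ roots $r_{0},r_{1},...,r_{m}$ with the same set $R$ of
neighbors outside $U$. Note that $y\in R$. Delete the other trees produced in
Step 2, and delete all descendants of $r_{0}$. Now the neighborhood of $r_{0}$
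is $R$, and for $i\geq1$ the neighborhood of $r_{i}$ consists of $R$ and the
children of $r_{i}$.

Pivot on the edge $yr_{0}$. In the description (iii), each $r_{i}$ with
$i\geq1$ lies in the class of vertices adjacent to $y$ only, and the union of
the other two classes is $R\backslash\{y\}$. The descendants of $r_{i}$ lie in
none of the classes. So the pivot removes all edges between $r_{i}$ and
$R\backslash\{y\}$, and after the names $y$ and $r_{0}$ are interchanged, the
neighbors of $r_{i}$ are exactly $r_{0}$ and the children of $r_{i}$. Thus
$r_{0}$ is the root of an induced copy of $T_{h,m}$, and no other vertex of
this tree has a neighbor outside it.

Step 4. \emph{Attaching the root to }$z$. The deletions in Step 3 did not
disconnect what remains of $X\cup\{z\}$, and by (ii) the pivot did not either.
Take a shortest path from $r_{0}$ to $z$ within this set. It meets the tree
only in $r_{0}$. Delete the vertices of $X$ outside the tree and this path,
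and then smooth the interior vertices of the path one at a time. None of them
is ever adjacent to a vertex of the tree other than $r_{0}$, so the edges
incident on those vertices do not change. At the end $r_{0}$ is adjacent to
$z$. $\blacksquare$

\subsection{Theorems \ref{main} and \ref{bound}}

Let $G$ satisfy the hypothesis of Theorem \ref{bound}, and let $t$ and $c$ be
as in Theorem \ref{rooted}. Put $\mu=k+\log m$, so that $\mu\geq2$. As
$d\geq2$, we have
\[
g\leq10k^{2}d,\qquad t\leq\mu+3\leq\tfrac{5}{2}\mu,\qquad2kd+3\leq2k^{2}d\mu.
\]
Hence $c+2\leq102k^{2}d\mu$. Also $2^{d-1}\leq2k$, so $d\leq\log(4k)$. It
follows that $\lambda(G)\geq h(c+2)\geq2+hc$.

We may assume that $G$ is connected. Choose a vertex $z$ that is not a cut
vertex, and let $X=V\backslash\{z\}$. Then $X$ is connected, $\rho(X)=1$ and
$\lambda(X)\geq1+hc$. Theorem \ref{rooted} produces $T_{h,m}$ as a
vertex-minor, and this proves Theorem \ref{bound}.

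Now let $T$ be any tree. It is a full subgraph of some $T_{h,m}$ with $h\geq1$
and $m\geq2$, and it is a circle graph. By Theorem \ref{grid} there is a
$k\geq1$, depending only on $T$, such that every graph with no vertex-minor
isomorphic to $T$ has rank-width at most $k$. By Theorem \ref{bound}, every
such graph has linear rank-width less than $102hk^{2}(k+\log m)\log(4k)$. This
proves Theorem \ref{main}.

For Corollary \ref{classes} we use two more published results. Adler and
Kant\'{e} \cite{AK} proved that the linear rank-width of a tree equals its
path-width, so trees have unbounded linear rank-width. Together with Theorem
\ref{main}, this gives part 1. It follows that the graphs with no vertex-minor
isomorphic to $H$ have bounded linear rank-width if and only if $H$ is
isomorphic to a vertex-minor of a tree. Kwon and Oum \cite{KO} proved that the
vertex-minors of trees are exactly the graphs of rank-width at most 1, and
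this gives part 2. $\blacksquare$

\section{Two examples}

The first example shows that the dependence on $h$ and $m$ in Theorem
\ref{bound} cannot be improved. Let $s=\lfloor h\log m\rfloor-1$. The tree
$T_{s,2}$ has $2^{s+1}-1<m^{h}$ vertices, so it has no vertex-minor isomorphic
to $T_{h,m}$. Its rank-width is at most 1. Its path-width is
$\lceil s/2\rceil$, so by \cite{AK},
\[
\lambda(T_{s,2})\geq\tfrac{1}{2}h\log m-1.
\]
For each fixed $k$, then, the least linear rank-width that forces $T_{h,m}$ in
graphs of rank-width at most $k$ has order $h\log m$. We do not know the best
dependence on $k$.

The second example shows that deletions alone do not suffice, even for
bipartite graphs of rank-width 1. Let $B_{h}$ have two vertices $v$ and
$v^{\prime}$ for each vertex $v$ of $T_{h,2}$, and an edge $uv^{\prime}$
whenever $u=v$ or $u$ is an ancestor of $v$. The neighborhoods of any two
unprimed vertices are nested or disjoint, so $B_{h}$ has no induced path on
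six vertices. On the other hand, pivoting on all the edges $vv^{\prime}$
replaces $\mathcal{A}(B_{h})$ by its inverse. The resulting graph has an edge
$u^{\prime}v$ exactly when $u=v$ or $u$ is the parent of $v$. It is a
subdivision of $T_{h,2}$ with one additional pendant vertex. So $B_{h}$ has
rank-width 1 and linear rank-width at least $h/2$, although every tree it
induces has diameter at most 4.

\end{document}
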